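\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[title]{appendix}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\setlist[enumerate]{label=\textup{(\arabic*)},topsep=4pt,itemsep=2pt}

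\title{Directional energy scaling and Poincar\'e profiles of connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $p\in[1,\infty)$, we compute up to constants the $L^p$-Poincar\'e profile of $N\rtimes_A\R$, where $N$ is a simply connected nilpotent Lie group and $A$ is a derivation with nonnegative eigenvalues. As applications, we obtain the profiles of all negatively curved homogeneous manifolds, and we complete the computation of the profiles of connected Lie groups, which Hume, Mackay and Tessera carried out in the unimodular case.
\end{abstract}

\section{Introduction}

In coarse geometry, the Poincar\'e profiles of Hume, Mackay and Tessera \cite{HMT20} measure how well connected the finite pieces of a space can be. They interpolate between volume growth and the separation profile of Benjamini, Schramm and Tim\'ar \cite{BST12}, and they are among the few invariants that are monotone under coarse embeddings. For negatively curved spaces, they are tied to families of curves in the boundary at infinity, and hence to conformal dimension; see \cite[Theorems 11--13]{HMT20} and \cite{HM25}.

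Our aim is to compute the following function for every connected Lie group.

\begin{definition}
Let $p\in[1,\infty)$. For a finite graph $\Gamma$ with at least two vertices, put
\[
h_p(\Gamma):=\inf_{f\text{ nonconstant}}\frac{\|\nabla f\|_p}{\|f-f_\Gamma\|_p},
\qquad
\|\nabla f\|_p^p:=\sum_{\{v,w\}\text{ edge}}|f(v)-f(w)|^p,
\]
where $f_\Gamma$ is the mean of $f$. The \emph{$L^p$-Poincar\'e profile} of a graph $X$ of bounded degree is
\[
\Lambda^p_X(r):=\sup\{\#\Gamma\cdot h_p(\Gamma):\ \Gamma\text{ a subgraph of }X,\ 2\le\#\Gamma\le r\}.
\]
The profile $\Lambda_G^p$ of a connected Lie group $G$ is that of a net in $G$; see Section~\ref{s.pre}.
\end{definition}

The profiles of connected unimodular Lie groups were computed in \cite{HMT22}. Much less is known without unimodularity. The basic examples are the \emph{Heintze groups} $N\rtimes_A\R$, where $N$ is nilpotent and the eigenvalues of $A$ have positive real parts. They model the negatively curved homogeneous manifolds \cite{Hei74}, and they are the subject of \cite[Question~8.7]{HMT22}. The closest earlier work is the partial answer of Hume and Mackay \cite{HM25}. For abelian $N$ and diagonalisable $A$, they determine the \emph{critical exponent}
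\[
p_\Lambda(G):=\inf\{p\ge1:\Lambda_G^p(r)\preceq r^{1-1/p}\}.
\]
Below this exponent, their lower bound, which comes from round trees, does not in general meet the upper bound of \cite{HMT22}. To our knowledge, even the growth exponent of $\Lambda^2_G$ was unknown for $G=\R^2\rtimes_{\diag(1,2)}\R$.

Let $N$ be a simply connected nilpotent Lie group of dimension $n$, with Lie algebra $\fn$. Let $A$ be a derivation of $\fn$ such that
\begin{equation}\label{e.A}
\text{all eigenvalues of $A$ lie in $[0,\infty)$, and }Q:=\tr A>0 .
\end{equation}
Put $\alpha_t:=e^{tA}$. Fix a basis $\cB_a$ of each generalised eigenspace of $A$, where $a$ denotes the eigenvalue, and let $\cB$ be the union of these bases. A \emph{monomial} in a list of vectors is a member of the list or an iterated bracket of members.

\begin{definition}\label{d.V}
Let $p\in[1,\infty)$, let $L$ be large, and put $\tau:=(p/Q)\log L$, so that $e^{Q\tau}=L^p$. Let $\cS_L$ be the list of the following vectors, where $Y\in\cB_a$ and $0\le j<n$:
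\begin{equation}\label{e.list}
\begin{cases}
L^{1+j}A^jY&\text{if }a=0,\\
LY&\text{if }0<pa<Q,\\
L\tau^{j+1/p}(A-a)^jY&\text{if }pa=Q,\\
\alpha_\tau Y&\text{if }pa>Q.
\end{cases}
\end{equation}
Define $V_p(L):=\max|\det_{\cB}(Z_1,\dots,Z_n)|$, where $Z_1,\dots,Z_n$ range over the monomials in $\cS_L$.
\end{definition}

Only finitely many determinants occur. Each has the form $L^c\tau^{i/p}P(\tau)$, with $i\ge0$ and $P$ a polynomial. Hence there are unique numbers $D(p)$ and $\kappa(p)\ge0$ such that
\begin{equation}\label{e.Dk}
V_p(L)\asymp L^{D(p)}(\log L)^{\kappa(p)}\qquad(L\to\infty).
\end{equation}
Our main result says that these two numbers, which are found by linear algebra, determine the profile.

\begin{theorem}\label{t.main}
Let $G=N\rtimes_A\R$ with $A$ as in \eqref{e.A}, let $X$ be a net in $G$, and let $p\in[1,\infty)$. There is $C\ge1$ such that the following hold for all sufficiently large $L$.
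\begin{enumerate}
\item\label{it.up} Every finite subgraph $\Gamma$ of $X$ with $\#\Gamma\ge V_p(L)$ satisfies $h_p(\Gamma)\le C/L$.
\item\label{it.low} Some subgraph $\Gamma$ of $X$ satisfies $C^{-1}V_p(L)\le\#\Gamma\le CV_p(L)$ and $h_p(\Gamma)\ge1/(CL)$.
\end{enumerate}
Consequently,
\begin{equation}\label{e.main}
\Lambda^p_G(r)\simeq r^{1-1/D(p)}(\log r)^{\kappa(p)/D(p)}.
\end{equation}
\end{theorem}

The cases in \eqref{e.list} resemble a dichotomy of Chen \cite{Che26}. For a local $p$-energy with Poincar\'e scale $\Psi$, he bounds the discrete energy at mesh $\delta$ by $\Psi(\delta)\delta^{-p}$ times the given energy. When this factor tends to zero, all curve families have zero $p$-modulus. When it stays bounded below, he finds a family of positive modulus, assuming a capacity bound and the chain condition. We use no theorem of \cite{Che26}, but we make a similar comparison separately in each eigendirection of $A$. The horosphere at height $t$ discretises $N$ by cells of volume $e^{Qt}$, whose length in a direction with eigenvalue $a$ is about $e^{at}$. The discrete energy of a function varying in that direction therefore scales like $e^{(pa-Q)t}$. If $pa>Q$, this energy vanishes as the mesh is refined, and the cheapest way to move in that direction is to climb to height $\tau$. If $pa<Q$, the curves in the lowest horosphere do best. If $pa=Q$, all heights contribute equally and a logarithm appears.

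The list \eqref{e.list} records the distances that can be travelled in these ways at equal cost, and brackets combine them into a box of volume comparable to $V_p(L)$. Part~\ref{it.up} is proved with a bump function on this box, and part~\ref{it.low} with families of paths that cross it. The eigenvalue zero needs a further device. The useful paths then descend to depth comparable to $L$, and their union is far too large, so we keep only a random sample of them.

For Heintze groups, the theorem takes the following form. Every Heintze group is quasi-isometric to one with real eigenvalues, so we lose nothing by restricting to that case.

\begin{corollary}\label{c.Hei}
Let $G=N\rtimes_A\R$, where $A$ has eigenvalues $0<a_1\le\dots\le a_n$, and let $p\in[1,\infty)$.
\begin{enumerate}
\item\label{it.H1} $\Lambda_G^p(r)\simeq r^{1-1/p}$ if and only if $p>Q/a_1$. Moreover $p_\Lambda(G)=Q/a_1$, which is Pansu's conformal dimension of the boundary \cite{Pan89}.
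\item\label{it.H2} If $p<Q/a_n$, then $\Lambda^p_G(r)\simeq r^{1-1/d(N)}$, where $d(N)$ is the degree of volume growth of $N$. For $n\ge2$, this includes the separation profile $\Lambda_G^1$.
\item\label{it.H3} If $N=\R^n$, then \eqref{e.main} holds with
\[
D(p)=\sum_{i=1}^n\max\Bigl(1,\frac{pa_i}{Q}\Bigr),\qquad
\kappa(p)=\sum_k\Bigl(\frac kp+\binom k2\Bigr),
\]
where $k$ runs over the sizes of the Jordan blocks of $A$ with eigenvalue $Q/p$.
\end{enumerate}
\end{corollary}

Our second application concerns arbitrary connected Lie groups. By \cite[Lemma~6.7]{Cor08}, each of them is quasi-isometric to a \emph{triangulable} group, that is, a simply connected solvable Lie group for which every $\ad H$ has only real eigenvalues.

\begin{theorem}\label{t.Lie}
Let $G$ be a noncompact connected Lie group, and let $\fg$ be the Lie algebra of a triangulable group quasi-isometric to $G$. Exactly one of the following holds, and the stated formula is then valid for every $p\in[1,\infty)$.
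\begin{enumerate}
\item\label{it.L1} $\fg$ is nilpotent, and $\Lambda^p_G(r)\simeq r^{1-1/d}$, where $d$ is the degree of volume growth.
\item\label{it.L2} Some $\ad H$, $H\in\fg$, has eigenvalues of both signs, and $\Lambda_G^p(r)\simeq r/\log r$.
\item\label{it.L3} $\fg=\fn\rtimes_A\R$ with $\fn$ nilpotent and $A$ as in \eqref{e.A}, and $\Lambda_G^p$ is given by \eqref{e.main}.
\end{enumerate}
\end{theorem}

Cases~\ref{it.L1} and~\ref{it.L2} follow from \cite{HMT20,HMT22}, and case~\ref{it.L3} is our contribution. It shows that the thick/thin dichotomy of \cite{HMT22} does not need unimodularity: either all profiles are $r/\log r$, or each is bounded by a power of $r$ with exponent less than one.

\begin{remark}\label{r.ex}
We illustrate the formula and one of its uses.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\fn$ be the Heisenberg algebra, with $[Y_1,Y_2]=Y_3$. For $A=\diag(1,1,2)$, we get $V_p(L)\asymp L^{\max(4,p)}$, with an extra factor $\log L$ at $p=4$. This recovers the profile of the complex hyperbolic plane \cite[Theorem~12]{HMT20}. For $A=\diag(1,0,1)$, the group is neither hyperbolic nor unimodular, and $V_p(L)\asymp L^{\max(4,p+2)}$, with an extra factor $\log L$ at $p=2$.
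\item A coarse embedding between groups as in Theorem~\ref{t.main} forces an inequality between the two functions $D$ at every $p$. For example, $\R^3\rtimes_{\diag(1,1,8)}\R$ does not coarsely embed into $\R^4\rtimes_{\diag(1,3,3,4)}\R$, since $D(5)=6$ for the first group and $D(5)=61/11$ for the second. Yet the target has the larger dimension, conformal dimension and separation profile.
\end{enumerate}
\end{remark}

Section~\ref{s.pof} contains the proof of Theorem~\ref{t.main}. Corollary~\ref{c.Hei} and Theorem~\ref{t.Lie} are deduced in Section~\ref{s.app}. Appendix~\ref{s.apdx} proves a lemma on finite graphs that is needed for the lower bound.

\begin{notation}
The following conventions apply throughout.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For profiles, $\varphi\preceq\psi$ means that $\varphi(r)\le C\psi(Cr+C)+C$ for some $C$ and all large $r$. We write $\varphi\simeq\psi$ if also $\psi\preceq\varphi$.
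\item For numbers, $x\lesssim y$ means $x\le Cy$, and $x\asymp y$ means $x\lesssim y\lesssim x$. Constants may depend on $G$, $p$ and $\cB$, but never on $L$ or on the subgraphs and functions considered.
\item A graph is identified with its vertex set, and a set of vertices with the subgraph it induces.
\end{enumerate}
\end{notation}

\subsection{Preliminaries}\label{s.pre}

Give a connected Lie group $G$ a left-invariant Riemannian distance $d$. A \emph{net} is a maximal $1$-separated set $X\subset G$, with two points joined by an edge if their distance is at most $3$. It has bounded degree and is quasi-isometric to $G$. Fix a Borel map $\pi:G\to X$ with $d(g,\pi(g))\le1$. Points at distance at most $1$ then have equal or adjacent images.

A map between graphs of bounded degree is \emph{regular} if it is Lipschitz and its fibres have bounded cardinality. If there is a regular map $X\to X'$, then $\Lambda_X^p\preceq\Lambda^p_{X'}$ \cite[Theorem~1]{HMT20}. Thus $\Lambda_G^p:=\Lambda_X^p$ is well defined up to $\simeq$, and it is monotone under coarse embeddings.

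Now let $G=N\rtimes_A\R$. We identify $N$ with $\fn$ by the exponential map and write $x\cdot y$ for the product in $N$. Lebesgue measure $\vol$, normalised by $\cB$, is invariant under left and right translations of $N$. The product in $G$ is
\[
(x,t)(y,s)=(x\cdot\alpha_ty,\ t+s).
\]
We call $t$ the \emph{height} of $(x,t)$. The left Haar measure of $G$ is $e^{-Qt}\dif x\dif t$. Let $|\cdot|$ be the Euclidean norm for which $\cB$ is orthonormal, and choose the metric on $G$ so that $\cB\cup\{\partial_t\}$ is orthonormal at the identity. By left invariance,
\begin{equation}\label{e.ball}
d((x,t),(x',t'))\le R\ \Longrightarrow\ |t'-t|\le R\text{ and }x'=x\cdot\alpha_ty\text{ with }|y|\le C_R .
\end{equation}
In particular, since $\det\alpha_t=e^{Qt}$,
\begin{equation}\label{e.fibre}
\vol\{x\in N:\pi(x,t)=v\}\lesssim e^{Qt}\qquad(v\in X,\ t\in\R).
\end{equation}

\section{Proof of Theorem \ref{t.main}}\label{s.pof}

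We begin with a uniform ball--box lemma. The use of a maximal determinant is due to Nagel, Stein and Wainger \cite{NSW85}; see also \cite{Gui73}.

Let $\cS$ be a finite list of vectors spanning $\fn$. Choose monomials $Z_1,\dots,Z_n$ in $\cS$ that maximise $|\det_\cB(Z_1,\dots,Z_n)|$, and call the maximum $V$. Put
\[
\Bigl\|\sum_ix_iZ_i\Bigr\|_\cS:=\max_i|x_i|,\qquad B(\lambda):=\{x\in N:\|x\|_\cS\le\lambda\}.
\]
Then $B(\lambda)$ is closed under inversion, and $\vol B(\lambda)=(2\lambda)^nV$.

\begin{lemma}\label{l.box}
Suppose that $\cS$ has at most $k$ members, and let $\lambda\ge1$. The following hold with $C$ depending only on $n$, $k$ and $\lambda$.
\begin{enumerate}
\item\label{it.b1} Every monomial in $\cS$ has norm at most $1$, and $B(\lambda)\cdot B(\lambda)\subset B(C)$.
\item\label{it.b2} $B(\lambda)$ is covered by at most $C$ left translates of $B(1)$.
\item\label{it.b3} There is a smooth $\phi:N\to[0,1]$, equal to $1$ on $B(1)$ and to $0$ outside $B(2)$, such that $|\frac{\mathrm d}{\mathrm du}\phi(x\cdot uY)|\le C\|Y\|_\cS$ for all $x\in N$ and $Y\in\fn$.
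\item\label{it.b4} Every element of $B(\lambda)$ is a product of at most $C$ factors $cS$, with $|c|\le1$ and $S\in\cS$.
\item\label{it.b5} Let $\cS'$ be another list with at most $k$ members. If each member of $\cS$ is a linear combination of $\cS'$ with coefficients in $[-\lambda,\lambda]$, then $\|\cdot\|_{\cS'}\le C\|\cdot\|_\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Cramer's rule and maximality, every monomial has coordinates in $[-1,1]$ in the basis $(Z_i)$. This applies to $[Z_i,Z_j]$, so the structure constants lie in $[-1,1]$. By the Baker--Campbell--Hausdorff formula, the group law in these coordinates is a polynomial with uniformly bounded degree and coefficients. This gives \ref{it.b1}. It also gives \ref{it.b3}, with a fixed bump function of the coordinates.

For \ref{it.b2}, choose a uniform $\epsilon>0$ with $B(\epsilon)\cdot B(\epsilon)\subset B(1)$. Take a maximal disjoint family of sets $x_i\cdot B(\epsilon)$ with $x_i\in B(\lambda)$. By \ref{it.b1} and a comparison of volumes, the family has boundedly many members, and the sets $x_i\cdot B(1)$ cover $B(\lambda)$.

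For \ref{it.b4}, consider all pairs consisting of a nilpotent Lie bracket on $\R^n$ with structure constants in $[-1,1]$ and a $k$-tuple of vectors in $[-1,1]^n$, such that each standard basis vector is a monomial in the tuple with at most $n$ letters. These pairs form a compact set. In the coordinates $(Z_i)$, our data belong to it, after padding $\cS$ with zeros.

Fix one such pair. Its tuple generates the Lie algebra, so the images of the countably many maps
\[
(-1,1)^m\ni(c_1,\dots,c_m)\longmapsto c_1S_{i_1}\cdot\ldots\cdot c_mS_{i_m}
\]
cover the group. By Sard's theorem, one of these maps is a submersion at some point. After appending the inverse word, we may assume that its value there is the identity. The map depends polynomially on the pair. By the inverse function theorem, its image therefore contains a fixed cube $[-\epsilon,\epsilon]^n$ for all nearby pairs. Compactness gives uniform $m$ and $\epsilon$. Since $x$ is the $j$th power of $x/j$, this proves \ref{it.b4}.

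For \ref{it.b5}, multilinearity expresses each $Z_i$ as a combination of boundedly many monomials in $\cS'$, with bounded coefficients. Now apply \ref{it.b1} to $\cS'$.
\end{proof}

From now on, $\|\cdot\|$, $B(\lambda)$ and $V=V_p(L)$ refer to the list $\cS_L$, and $L$ is so large that $5\le\tau\le L$. The next lemma is the comparison of scales described in the introduction. Put
\[
\omega(t):=\max\{\|\alpha_tY\|:|Y|\le1\}.
\]
Clearly $\omega(t+u)\le C_R\,\omega(t)$ for $|u|\le R$.

\begin{lemma}\label{l.omega}
We have $\|\alpha_1x\|\lesssim\|x\|$ for all $x\in\fn$, and
\begin{equation}\label{e.omega}
\sup_{-L\le t\le0}\omega(t)\lesssim\frac1L,\qquad
\int_0^\tau\omega(t)^pe^{-Qt}\dif t\lesssim\frac1{L^p}.
\end{equation}
Consequently $\omega\lesssim1$ on $[-L,\tau]$, and $V\gtrsim L^n$.
\end{lemma}

\begin{proof}
By \eqref{e.list}, the automorphism $\alpha_1$ maps each member of $\cS_L$ to a combination of members with bounded coefficients. It therefore does the same to monomials, which proves the first claim.

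Let $Y\in\cB_a$ and $-L\le t\le\tau$. Expand $\alpha_tY=e^{at}\sum_{j<n}t^j(A-a)^jY/j!$, and in the last case below write $\alpha_tY=\alpha_\tau(\alpha_{t-\tau}Y)$. Since the members of $\cS_L$ have norm at most $1$,
\[
\|\alpha_tY\|\lesssim
\begin{cases}
L^{-1}&\text{if }a=0,\\
L^{-1}e^{at}(1+|t|)^n&\text{if }0<pa<Q,\\
L^{-1}\tau^{-1/p}e^{at}(1+|t|/\tau)^n&\text{if }pa=Q,\\
e^{-a(\tau-t)}(1+\tau-t)^n&\text{if }pa>Q.
\end{cases}
\]
Each line satisfies both bounds in \eqref{e.omega}; for the last line, use $e^{Q\tau}=L^p$.

The integral bound gives $\omega(t)^p\lesssim e^{Q(t-\tau)}\le1$ on $[0,\tau]$. The bound on $\omega(0)$ shows that $B(1)$ contains a Euclidean ball of radius comparable to $L$, so $V\gtrsim L^n$.
\end{proof}

\begin{lemma}\label{l.count}
Fix $\lambda,R\ge1$ and let $-L-R\le t\le\tau+R$. The $R$-neighbourhood of $B(\lambda)\times\{t\}$ lies in $B(C)\times[t-R,t+R]$. Any $1$-separated subset of $B(\lambda)\times[t,t+1]$ has at most $CVe^{-Qt}$ points. Here $C$ may depend on $\lambda$ and $R$.
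\end{lemma}

\begin{proof}
The first claim follows from \eqref{e.ball}, the bound $\omega\lesssim1$ and Lemma~\ref{l.box}-\ref{it.b1}. For the second, the balls of radius $1/2$ about the points are disjoint and have a fixed Haar measure. They lie in $B(C)\times[t-1,t+2]$, whose Haar measure is at most a constant times $Ve^{-Qt}$.
\end{proof}

We can now prove the upper bound. We use the following observation. If $f:\Gamma\to[0,1]$ vanishes on at least half of $\Gamma$ and equals $1$ at $k\ge1$ vertices, then $\|f-f_\Gamma\|_p^p\ge2^{-p}k$. Hence
\begin{equation}\label{e.test}
h_p(\Gamma)^p\le2^p\|\nabla f\|_p^p/k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.main}-\ref{it.up}]
Let $r:=\#\Gamma\ge V$, and let $\epsilon\in(0,1/2)$ be a constant to be fixed below. We use only that $\Gamma$ is $1$-separated and that its edges have length at most $3$. We may therefore translate $\Gamma$ so that $-L/2$ is a median of the heights of its vertices.

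Suppose that at least $\epsilon r/2$ vertices have height greater than $-L/3$. Then \eqref{e.test}, applied to $\min(1,6(t+L/2)_+/L)$, gives $h_p(\Gamma)\le C_\epsilon/L$. The same argument applies to heights less than $-2L/3$. We may thus assume that the set $\Gamma'$ of vertices with height in $[-2L/3,-L/3]$ contains all but $\epsilon r$ vertices.

Let $\chi:\R\to[0,1]$ be $3/L$-Lipschitz, equal to $1$ on $[-2L/3,-L/3]$ and to $0$ outside $[-L,0]$. Let $\psi(t):=\min(1,(\tau+1-t)_+)$, and take $\phi$ from Lemma~\ref{l.box}-\ref{it.b3}. For $z\in N$ and an integer $s\le0$, define
\[
F_{z,s}(x,t):=\phi(x')\psi(t')\chi(t),\qquad\text{where }(x',t'):=(z,s)^{-1}(x,t).
\]
On the support of $F_{z,s}$, we have $x'\in B(2)$ and $-L\le t'\le\tau+1$, because $t'=t-s\ge t$. There, almost everywhere,
\begin{equation}\label{e.grad}
|\nabla F_{z,s}|\lesssim\omega(t')+L^{-1}+\mathbf 1_{[\tau,\tau+1]}(t').
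\end{equation}

We first bound the energy of $F_{z,s}$ on $\Gamma$, by integrating \eqref{e.grad} along a geodesic joining the ends of each edge. An edge with an end at $t'\le0$ contributes at most $CL^{-p}$, by \eqref{e.omega}. For an integer $k\in[0,\tau+4]$, Lemma~\ref{l.count} shows that at most $CVe^{-Qk}$ contributing edges have an end with $t'\in[k,k+1]$. No other edge contributes. Hence, by \eqref{e.omega},
\begin{equation}\label{e.energy}
\|\nabla F_{z,s}\|_p^p\lesssim rL^{-p}+V\sum_{0\le k\le\tau+4}e^{-Qk}\bigl(\omega(k)^p+L^{-p}\bigr)+Ve^{-Q\tau}\lesssim rL^{-p}.
\end{equation}

Next we bound the support. Put $R:=B(1)\times(-\infty,\tau]$ and
\[
M(s):=\max_{z\in N}\#\bigl(\Gamma'\cap(z,s)R\bigr).
\]
Note that $F_{z,s}=1$ on $\Gamma'\cap(z,s)R$, and that $M(s)=0$ when $s$ is very negative. By Lemma~\ref{l.count}, at most $CVL^{-p}$ vertices in the support of $F_{z,s}$ have $t'>\tau-1$. The others lie in
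\[
(z,s)\bigl(B(2)\times(-\infty,\tau-1]\bigr)=(z,s-1)\bigl(\alpha_1B(2)\times(-\infty,\tau]\bigr).
\]
By Lemmas~\ref{l.omega} and~\ref{l.box}-\ref{it.b2}, this set is covered by boundedly many sets $(z',s-1)R$. Thus $F_{z,s}$ is nonzero at no more than $CVL^{-p}+CM(s-1)+\epsilon r$ vertices, with $C$ independent of $\epsilon$. We fix $\epsilon$ so small that, for large $L$,
\begin{equation}\label{e.half}
M(s-1)\le\epsilon r\ \Longrightarrow\ \text{every }F_{z,s}\text{ vanishes on at least half of }\Gamma.
\end{equation}

\emph{Case 1. $M(s)>\epsilon r$ for some integer $s\le0$.} Take the least such $s$, and a point $z$ that attains $M(s)$. Then \eqref{e.test}, \eqref{e.energy} and \eqref{e.half} give $h_p(\Gamma)\lesssim1/L$.

\emph{Case 2. $M(s)\le\epsilon r$ for all integers $s\le0$.} Every $F_{z,0}$ vanishes on at least half of $\Gamma$. Its support lies at heights in $[-L,0]$, so it is $C/L$-Lipschitz. By Lemma~\ref{l.count}, an edge with an end at $(x,t)$ contributes to its energy only if $z\in x\cdot B(C)$. Therefore
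\[
\int_N\|\nabla F_{z,0}\|_p^p\dif z\lesssim rVL^{-p},\qquad
\int_N\#\{v\in\Gamma:F_{z,0}(v)=1\}\dif z\ge\#\Gamma'\cdot\vol B(1)\ge rV .
\]
So for some $z$, the function $F_{z,0}$ equals $1$ at $k\ge1$ vertices and has energy at most $CkL^{-p}$. Again \eqref{e.test} gives $h_p(\Gamma)\lesssim1/L$.
\end{proof}

We turn to the lower bound, which uses averages over families of paths, as in \cite{HMT20,HM25}. We first replace $\cS_L$ by a list of horizontal moves. For $1\le i\le n$, put $s_i:=-L(\frac12+\frac i{2n})$, and let $t_i$ be any point of
\[
I_i:=\Bigl[\frac{(2i-1)\tau}{2n},\frac{i\tau}n\Bigr].
\]
Let $\cS'$ be the list of the vectors $\ell\,\alpha_tY$, where $Y\in\cB_a$ and
\begin{equation}\label{e.moves}
(\ell,t)=
\begin{cases}
(L,s_i),\quad 1\le i\le n,&\text{if }a=0,\\
(L,0)&\text{if }0<pa<Q,\\
(L\tau^{1/p}e^{-at_i},t_i),\quad 1\le i\le n,&\text{if }pa=Q,\\
(1,\tau)&\text{if }pa>Q.
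\end{cases}
\end{equation}
In every case $\ell\ge1$. For $S=\ell\alpha_tY$, the curve $c\mapsto(x\cdot cS,t)$ in $G$ has speed $\ell$. Let $\cS^0$ be the part of $\cS'$ with $a=0$. It does not depend on the choice of the $t_i$.

\begin{lemma}\label{l.chain}
There are $1\le\lambda\le\lambda'$, independent of $L$ and the $t_i$, such that $\Omega:=B(\lambda)$ and $\Omega^+:=B(\lambda')$ have the following properties. If $x\in\Omega$, $|c|\le2$ and $S\in\cS'$, then $x\cdot cS\in\Omega^+$. For every bounded Borel function $u$ on $\Omega^+$,
\begin{equation}\label{e.chain}
\fint_{B(1)}\fint_{B(1)}|u(x)-u(y)|\dif x\dif y\lesssim\sum_{S\in\cS'}\Delta_u(S),
\end{equation}
where
\[
\Delta_u(S):=\fint_\Omega\fint_{-2}^2|u(x\cdot cS)-u(x)|\dif c\dif x .
\]
\end{lemma}

\begin{proof}
The numbers $s_i/L$ are bounded and $1/(2n)$-separated, and so are the numbers $t_i/\tau$. Their Vandermonde matrices are thus bounded, with bounded inverses. Expanding $\alpha_t$, we see that the members of each of $\cS_L$ and $\cS'$ are combinations of the members of the other, with bounded coefficients. By Lemma~\ref{l.box}-\ref{it.b5}, the two norms are comparable.

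By Lemma~\ref{l.box}-\ref{it.b1} and \ref{it.b4}, there is a constant $m$ such that every $g\in B(1)\cdot B(1)$ can be written as $c_1S_1\cdot\ldots\cdot c_mS_m$, with $|c_i|\le1$ and $S_i\in\cS'$. Choose $\lambda$ so that
\[
x_i:=x\cdot c_1S_1\cdot\ldots\cdot c_iS_i\in\Omega
\]
for all $x\in B(1)$, all such words and $0\le i\le m$. Then choose $\lambda'$ so that the first property holds.

For $|c|\le1$, we have $x_{i-1}\cdot cS_i=x_i\cdot(c-c_i)S_i$. Hence
\[
|u(x_i)-u(x_{i-1})|\le|u(x_{i-1}\cdot cS_i)-u(x_{i-1})|+|u(x_i\cdot(c-c_i)S_i)-u(x_i)|.
\]
Average over $c\in[-1,1]$ and $x\in B(1)$, and sum over $i$. Since $x\mapsto x_i$ preserves volume,
\[
\fint_{B(1)}|u(x\cdot g)-u(x)|\dif x\lesssim\sum_{S\in\cS'}\Delta_u(S).
\]
Now substitute $y=x\cdot g$ in \eqref{e.chain}, and use $\vol(B(1)\cdot B(1))\lesssim V$.
\end{proof}

Let $\Gamma_0:=\pi(\Omega^+\times[0,\tau])$. This graph is connected, and $\#\Gamma_0\lesssim V$ by Lemma~\ref{l.count}. Given a finite set $\Gamma\subset X$ containing $\Gamma_0$ and a function $f:\Gamma\to[0,1]$, we write
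\begin{equation}\label{e.eta}
u(x):=f(\pi(x,0)),\qquad
\rho(v):=\max_{w\in\Gamma,\ d(v,w)\le3}|f(v)-f(w)|,\qquad
\eta:=LV^{-1/p}\|\rho\|_p .
\end{equation}
Then $\|\rho\|_p\le2\|\nabla f\|_p$, and $\osc_Tf\le\sum_{v\in T}\rho(v)$ for every connected $T\subset\Gamma$.

To $x\in\Omega$, $|c|\le2$ and $S=\ell\alpha_tY\in\cS'$ we attach a \emph{chain} in $G$. It moves vertically from $(x,0)$ to $(x,t)$ through the integer heights, then horizontally to $(x\cdot cS,t)$ in $\lceil2\ell\rceil$ equal steps, and finally back to $(x\cdot cS,0)$ through the integer heights. Consecutive points are at distance at most $1$, so the image of the chain under $\pi$ is connected. For fixed $c$ and $S$, each point of the chain has the form $(x\cdot g,t')$ with $g$ and $t'$ independent of $x$.

\begin{lemma}\label{l.pos}
For every such $\Gamma$ and $f$, the heights $t_i\in I_i$ can be chosen so that $\Delta_u(S)\lesssim\eta$ for all $S\in\cS'\setminus\cS^0$.
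\end{lemma}

\begin{proof}
Let $E(t)$ be the sum of $\rho(v)^p$ over the vertices $v\in\Gamma$ whose height is within $1$ of $t$. Then $E(t)\le\|\rho\|_p^p$ and $\int_\R E=2\|\rho\|_p^p$. So we can choose $t_i\in I_i$ with $E(t_i)\le4n\tau^{-1}\|\rho\|_p^p$. By H\"older's inequality and \eqref{e.fibre},
\[
\frac1V\int_{\Omega^+}\rho(\pi(x,t))\dif x\lesssim\bigl(e^{Qt}E(t)/V\bigr)^{1/p}\qquad(0\le t\le\tau).
\]
For $S=\ell\alpha_tY\notin\cS^0$, the chain lies in $\Omega^+\times[0,\tau]$. Summing the last estimate over its points gives
\[
\Delta_u(S)\lesssim V^{-1/p}\Bigl(\sum_{0\le k\le\tau}e^{Qk/p}\|\rho\|_p+\ell e^{Qt/p}E(t)^{1/p}\Bigr).
\]
The sum over $k$ is at most $CL\|\rho\|_p$. If $pa\ne Q$, then $\ell e^{Qt/p}=L$. If $pa=Q$, then $\ell e^{Qt/p}=L\tau^{1/p}$, and the choice of $t_i$ cancels the factor $\tau^{1/p}$.
\end{proof}

The chains attached to $\cS^0$ leave $\Gamma_0$, and we can afford only about $V/L$ of them. We choose them at random, in the spirit of cut sparsification \cite{BK96}.

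\begin{lemma}\label{l.zero}
For every $\epsilon\in(0,1)$ and all large $L$, there is a finite set $\Gamma$ with $\Gamma_0\subset\Gamma\subset X$ and $\#\Gamma\le C_\epsilon V$, such that every $f:\Gamma\to[0,1]$ satisfies
\[
\sum_{S\in\cS^0}\Delta_u(S)\le C\epsilon+C_\epsilon\eta .
\]
The constant $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
If $\cS^0$ is empty, take $\Gamma=\Gamma_0$. Otherwise, take a rooted spanning tree of $\Gamma_0$, and repeatedly cut off a minimal descendant subtree with at least $L$ vertices. This divides $\Gamma_0$ into $k\le\#\Gamma_0/L+1\lesssim V/L$ connected \emph{pieces}, each with at most $CL$ vertices. For $x\in\Omega^+$, let $T(x)$ be the piece containing $\pi(x,0)$.

Choose $x\in\Omega$, $c\in[-2,2]$ and $S\in\cS^0$ uniformly and independently, and put $x':=x\cdot cS$. Let $P$ be the image under $\pi$ of the attached chain. We call
\[
W:=T(x)\cup P\cup T(x')
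\]
a \emph{wire}. It is connected and has at most $CL$ vertices. We claim that, for every fixed wire $W_0$,
\begin{equation}\label{e.meet}
\mathbb P(W\cap W_0\ne\emptyset)\lesssim L/V .
\end{equation}
By \eqref{e.fibre}, a chain point at height $t$ is mapped to a given vertex with probability at most $Ce^{Qt}/V$. The horizontal part of the chain lies below height $-L/2$. Hence each vertex belongs to $P$ with probability at most
\[
CV^{-1}\Bigl(\sum_{j\ge0}e^{-Qj}+Le^{-QL/2}\Bigr)\lesssim V^{-1},
\]
and $P$ meets $W_0$ with probability at most $CL/V$. Next, only chain points of height at least $-2$ can be mapped into $\Gamma_0$, so $W_0$ meets boundedly many pieces. By \eqref{e.fibre}, each of $T(x)$ and $T(x')$ equals a given piece with probability at most $CL/V$. This proves \eqref{e.meet}.

Take $M$ independent wires $W_j$, with endpoints $x_j$ and $x_j'$. Here $V/L\le M\le C_\epsilon V/L$, and $M$ is so large that $2^ke^{-2\epsilon^2M}\le1/4$. Say that a union $U$ of pieces \emph{separates} a wire if it contains exactly one of $\pi(x,0)$ and $\pi(x',0)$. By Hoeffding's inequality and a union bound, with probability at least $3/4$,
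\begin{equation}\label{e.cuts}
\mathbb P(U\text{ separates }W)\le\epsilon+\frac1M\#\{j:U\text{ separates }W_j\}\qquad\text{for all }2^k\text{ unions }U.
\end{equation}
Call $j$ \emph{crowded} if $W_j$ meets more than $K$ of the other wires. By \eqref{e.meet} and Markov's inequality, we can choose $K\le C_\epsilon$ so that each $j$ is crowded with probability at most $\epsilon/4$. Then, with probability at least $3/4$, at most $\epsilon M$ indices are crowded. Fix a sample with this property and \eqref{e.cuts}, and put $\Gamma:=\Gamma_0\cup\bigcup_jW_j$. Then $\#\Gamma\le C_\epsilon V$.

Let $f:\Gamma\to[0,1]$, and put $\bar u(x):=\min_{T(x)}f$. By \eqref{e.fibre} and H\"older's inequality,
\begin{equation}\label{e.ubar}
\frac1V\int_{\Omega^+}|u-\bar u|\dif x\lesssim\frac1V\sum_{\text{pieces }T}\#T\cdot\osc_Tf\lesssim\frac LV\sum_{v\in\Gamma_0}\rho(v)\lesssim\eta .
\end{equation}
Apply \eqref{e.cuts} to the union of the pieces $T$ with $\min_Tf>\theta$, and integrate over $\theta\in[0,1]$. Each vertex lies in at most $K+1$ wires that are not crowded, so
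\begin{align*}
\mathbb E|\bar u(x')-\bar u(x)|
&\le\epsilon+\frac1M\sum_j|\bar u(x_j')-\bar u(x_j)|
\le2\epsilon+\frac1M\sum_{j\text{ not crowded}}\osc_{W_j}f\\
&\le2\epsilon+\frac{K+1}M(\#\Gamma)^{1-1/p}\|\rho\|_p\le2\epsilon+C_\epsilon\eta .
\end{align*}
Both $x$ and $x'$ have density at most $1/V$ on $\Omega^+$. By \eqref{e.ubar}, we may thus replace $\bar u$ by $u$ at a cost of $C\eta$. Finally, $\sum_{S\in\cS^0}\Delta_u(S)=\#\cS^0\cdot\mathbb E|u(x')-u(x)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}-\ref{it.low}]
Take $\Gamma$ from Lemma~\ref{l.zero}. Let $\mu$ be the image of the uniform probability measure on $B(1)$ under $x\mapsto\pi(x,0)$. By \eqref{e.fibre}, $\mu(\{v\})\lesssim1/V$ for every $v$. In particular, $\#\Gamma\gtrsim V$.

Let $f:\Gamma\to[0,1]$ satisfy $\mu(f=0)\ge1/10$ and $\mu(f=1)\ge1/10$. Choose the $t_i$ by Lemma~\ref{l.pos}. Together with Lemmas~\ref{l.chain} and~\ref{l.zero}, this gives
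\[
\frac1{50}\le\fint_{B(1)}\fint_{B(1)}|u(x)-u(y)|\dif x\dif y\le C\epsilon+C_\epsilon\eta ,
\]
with $C$ independent of $\epsilon$. Fix $\epsilon$ so that $C\epsilon\le1/100$. Then $\eta\gtrsim1$, and so $\|\nabla f\|_p^p\gtrsim VL^{-p}$. We now have $\#\Gamma\asymp V$ and $\mu(\{v\})\lesssim1/\#\Gamma$. Lemma~\ref{l.extract} therefore gives a subgraph $\Gamma'$ with $\#\Gamma'\asymp V$ and $h_p(\Gamma')\gtrsim1/L$.
\end{proof}

It remains to deduce \eqref{e.main}. The function $V_p$ is continuous, and $D(p)\ge n\ge1$ by Lemma~\ref{l.omega}. So each large $r$ equals $V_p(L)$ for some large $L$, and \eqref{e.Dk} gives
\[
r/L\asymp r^{1-1/D(p)}(\log r)^{\kappa(p)/D(p)}.
\]
The right side is nondecreasing in $r$. Parts~\ref{it.up} and~\ref{it.low} now give the two inequalities in \eqref{e.main}.\qed

\section{Application to connected Lie groups}\label{s.app}

We first evaluate $V_p$ for Heintze groups. By Lemma~\ref{l.box}-\ref{it.b5}, the numbers $D(p)$ and $\kappa(p)$ do not depend on the bases $\cB_a$. We may therefore take $\cB$ to be a Jordan basis.

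\begin{proof}[Proof of Corollary \ref{c.Hei}]
We start with \ref{it.H3}. All brackets vanish, so $V_p(L)$ is a product over the generalised eigenspaces. One of dimension $m$ contributes $L^m$ if $pa<Q$, and $e^{ma\tau}=L^{mpa/Q}$ if $pa>Q$. If $pa=Q$, each member of \eqref{e.list} is a multiple of a basis vector. The largest multiples that occur in a block of size $k$ are $L\tau^{j+1/p}$, $0\le j<k$. Multiplying these factors gives the formulas.

For \ref{it.H1}, suppose first that $p>Q/a_1$. Then $\cS_L=\alpha_\tau\cB$. Since $\alpha_\tau$ is an automorphism, $V_p(L)\asymp\det\alpha_\tau=L^p$. Now suppose that $p\le Q/a_1$. Using only the monomials with one letter, we see that $V_p(L)$ is at least its value in the abelian case. By \ref{it.H3}, either $D(p)>p$, or $D(p)=p$ and $\kappa(p)>0$. In both cases $\Lambda_G^p(r)\not\preceq r^{1-1/p}$.

For \ref{it.H2}, we have $\cS_L=L\cB$. Hence $\kappa(p)=0$, and $D(p)$ is the largest total number of letters in a basis of $\fn$ made of monomials in $\cB$. Let $\fn=\fn^1\supset\fn^2\supset\cdots$ be the lower central series. At most $\dim\fn^i$ members of such a basis have $i$ or more letters. Equality holds for all $i$ when the basis is adapted to the series. Thus $D(p)=\sum_i\dim\fn^i$, which equals $d(N)$ by \cite{Gui73}.
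\end{proof}

For Theorem~\ref{t.Lie}, we need three known results, each valid for all $p\in[1,\infty)$.
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{K1} A connected Lie group of polynomial growth of degree $d\ge1$ has $\Lambda^p(r)\simeq r^{1-1/d}$ \cite[Theorem~7 and Sections~8--9]{HMT20}.
\item\label{K2} Every connected Lie group has $\Lambda^p(r)\preceq r/\log r$. Indeed, it has finite Assouad--Nagata dimension \cite{HP13} and at most exponential growth, so \cite[Section~9]{HMT20} applies.
\item\label{K3} The groups $\mathrm{SOL}_b:=\R^2\rtimes_{\diag(1,-b)}\R$, for $b>0$, and $\mathrm{Osc}:=\mathrm{Heis}_3\rtimes_{\diag(1,-1,0)}\R$ have $\Lambda^p(r)\simeq r/\log r$ \cite{HMT22}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t.Lie}]
We may assume that $G$ is triangulable. The three algebraic conditions exclude one another. If $\fg$ is nilpotent, apply \ref{K1}.

Suppose that $\ad H$ has eigenvalues of both signs. We recall the reduction to \ref{K3}, which is due to \cite{HMT22}. Eigenvectors of $\ad H$ with nonzero eigenvalue lie in the nilpotent algebra $\mathfrak m:=[\fg,\fg]$. Let $(\mathfrak m^i)$ be its lower central series. Choose eigenvectors $Y_+\in\mathfrak m^i$ and $Y_-\in\mathfrak m^j$, with positive and negative eigenvalue respectively, so that $i+j$ is maximal. Put $Z:=[Y_+,Y_-]$.

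If $Z=0$, then $H$, $Y_+$ and $Y_-$ span the Lie algebra of some $\mathrm{SOL}_b$. If $Z\ne0$, then maximality forces its eigenvalue to be zero. It also forces $[Z,Y_\pm]=0$, so $H$, $Y_+$, $Y_-$ and $Z$ span the Lie algebra of $\mathrm{Osc}$. Connected Lie subgroups of a simply connected solvable group are closed and simply connected, and the inclusion of a closed connected subgroup is a coarse embedding. Hence \ref{K2} and \ref{K3} give case~\ref{it.L2}.

In the remaining case, consider the diagonal entries of the adjoint representation in a triangularising basis. They are real linear forms on $\fg$ that vanish on $[\fg,\fg]$. They are not all zero, and no two of them take opposite signs at any $H$. They are therefore nonnegative multiples of one nonzero form $\beta$. The ideal $\fn:=\ker\beta$ is nilpotent by Engel's theorem. Choose $H$ with $\beta(H)=1$, and put $A:=\ad H|_\fn$. Then $A$ satisfies \eqref{e.A} and $G=N\rtimes_A\R$, so Theorem~\ref{t.main} applies.
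\end{proof}

\begin{appendices}
\section{Extraction of a subgraph with a large Poincar\'e constant}\label{s.apdx}

In this appendix, we pass from an energy bound for functions that separate a measure to a bound on $h_p$ for a large subgraph. The proof combines Maz'ya's truncation method \cite{Maz11} with the repeated removal of poorly attached sets, which is standard for $p=1$; see \cite{Hum17}.

\begin{lemma}\label{l.extract}
For $p\in[1,\infty)$ and $C_0\ge1$, there is $c>0$ with the following property. Let $\Gamma$ be a finite graph with $\#\Gamma\ge4C_0$. Let $\mu$ be a probability measure on $\Gamma$ with $\mu(\{v\})\le C_0/\#\Gamma$ for all $v$. Suppose that $\|\nabla f\|_p^p\ge\mathcal E$ for every $f:\Gamma\to[0,1]$ with $\mu(f=0)\ge1/10$ and $\mu(f=1)\ge1/10$. Then some induced subgraph $\Gamma'$ satisfies
\[
\#\Gamma'\ge\frac{\#\Gamma}{2C_0}\qquad\text{and}\qquad h_p(\Gamma')^p\ge\frac{c\,\mathcal E}{\#\Gamma}.
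\]
\end{lemma}

We first carry out the truncation.

\begin{lemma}\label{l.trunc}
Let $\delta\in(0,1]$, and let $H$ be a finite graph with $\#H\ge2$ and $h_p(H)<h$. There is $g:H\to[0,1]$ such that $S:=\{g=1\}$ is nonempty and
\[
\#\{g>0\}\le\tfrac12\#H,\qquad\#\{0<g<1\}\le\delta\,\#S,\qquad\|\nabla g\|_p^p\le C_{p,\delta}\,h^p\,\#S .
\]
\end{lemma}

\begin{proof}
Choose $f_0$ with $\|\nabla f_0\|_p<h\|f_0-(f_0)_H\|_p$, and subtract a median from it. Then $\|\nabla f_0\|_p<2h\|f_0\|_p$. The energies of the positive and negative parts of $f_0$ add up to at most the energy of $f_0$. So one of these parts, say $f$, is nonzero and satisfies $\|\nabla f\|_p\le2h\|f\|_p$. It vanishes on at least half of $H$.

Define $b\in(0,1]$ by $(1+b)^p=1+\delta/2$. For $\theta>0$, put
\[
g_\theta:=\min\Bigl(1,\frac{(f-\theta)_+}{b\theta}\Bigr).
\]
All integrals below are over $(0,\infty)$ with respect to $p\theta^{p-1}\dif\theta$. We have
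\[
J:=\int\#\{g_\theta=1\}=(1+b)^{-p}\|f\|_p^p>0,\qquad
\int\#\{0<g_\theta<1\}=\|f\|_p^p-J=\frac\delta2J .
\]
Consider an edge on which $f$ takes the values $x<y$. The two values of $g_\theta$ differ only if $x/2<\theta<y$, and they differ by at most $\min(1,(y-x)/(b\theta))$. If $y\le2x$, the integral of the $p$th power of the difference is at most $pb^{-p}(\log4)(y-x)^p$. If $y>2x$, it is at most $y^p\le2^p(y-x)^p$. Hence $\int\|\nabla g_\theta\|_p^p\le C'h^pJ$, where $C'$ depends only on $p$ and $\delta$. It follows that
\[
\int\Bigl(\frac{\#\{0<g_\theta<1\}}\delta+\frac{\|\nabla g_\theta\|_p^p}{4C'h^p}\Bigr)\le\frac34J<\int\#\{g_\theta=1\}.
\]
For some $\theta$, the integrand on the left is smaller than the one on the right. Take $g=g_\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.extract}]
Let $h$ be any number larger than $h_p(\Gamma')$ for all induced subgraphs with $\#\Gamma'\ge\#\Gamma/(2C_0)$. It suffices to prove that $\mathcal E\le Ch^p\#\Gamma$, with $C$ depending only on $p$ and $C_0$. Put $\delta:=1/(10C_0)$ and $H_1:=\Gamma$.

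Suppose that $H_i$ has been defined and that $\mu(H_i)>9/10$. Then $\#H_i\ge\#\Gamma/(2C_0)\ge2$, so Lemma~\ref{l.trunc} gives a function $g$ on $H_i$. Put $g_i:=g$ if $\mu(g=1)\le1/2$, and $g_i:=1-g$ otherwise. Since $\#\{g=0\}\ge\#\{g=1\}$, in both cases the set $S_i:=\{g_i=1\}$ is nonempty and
\[
\mu(S_i)\le\tfrac12,\qquad\#\{0<g_i<1\}\le\delta\,\#S_i,\qquad\|\nabla g_i\|_p^p\le Ch^p\,\#S_i ,
\]
where the energy is computed in $H_i$. Put $H_{i+1}:=H_i\setminus S_i$. Stop at the first $k$ with $\mu(H_{k+1})\le9/10$. Then $\mu(H_{k+1})>2/5$.

Extend each $g_i$ by zero to $\Gamma$, and put $F:=\max_{i\le k}g_i$. Then $\{F=1\}=\Gamma\setminus H_{k+1}$ has measure at least $1/10$. The set $\{0<F<1\}$ has at most $\delta\#\Gamma$ vertices, and hence measure at most $1/10$. Thus $\mu(F=0)\ge3/10$.

Let $\{v,w\}$ be an edge with $F(v)>F(w)$, and choose $i$ with $F(v)=g_i(v)$. Then $v\in H_i$. Also $w\in H_{k+1}\subset H_i$, because $F(w)<1$. So $\{v,w\}$ is an edge of $H_i$, and $F(v)-F(w)\le g_i(v)-g_i(w)$. Since the sets $S_i$ are disjoint,
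\[
\mathcal E\le\|\nabla F\|_p^p\le Ch^p\sum_{i\le k}\#S_i\le Ch^p\,\#\Gamma .\qedhere
\]
\end{proof}
\end{appendices}

\begin{thebibliography}{HMT22}\small

\bibitem[BK96]{BK96} A.~Bencz\'ur and D.~Karger, Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time, \emph{Proc. 28th ACM Symposium on Theory of Computing} (1996), 47--55.

\bibitem[BST12]{BST12} I.~Benjamini, O.~Schramm and \'A.~Tim\'ar, On the separation profile of infinite graphs, \emph{Groups Geom. Dyn.} 6 (2012), 639--658.

\bibitem[Che26]{Che26} A.~Chen, Walk dimension and vanishing curve modulus in metric measure spaces, arXiv:2606.27869 (2026).

\bibitem[Cor08]{Cor08} Y.~de Cornulier, Dimension of asymptotic cones of Lie groups, \emph{J. Topol.} 1 (2008), 342--361.

\bibitem[Gui73]{Gui73} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973), 333--379.

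\bibitem[Hei74]{Hei74} E.~Heintze, On homogeneous manifolds of negative curvature, \emph{Math. Ann.} 211 (1974), 23--34.

\bibitem[HP13]{HP13} J.~Higes and I.~Peng, Assouad--Nagata dimension of connected Lie groups, \emph{Math. Z.} 273 (2013), 283--302.

\bibitem[Hum17]{Hum17} D.~Hume, A continuum of expanders, \emph{Fund. Math.} 238 (2017), 143--152.

\bibitem[HM25]{HM25} D.~Hume and J.~M.~Mackay, Connecting conformal dimension and Poincar\'e profiles, arXiv:2511.10469 (2025).

\bibitem[HMT20]{HMT20} D.~Hume, J.~M.~Mackay and R.~Tessera, Poincar\'e profiles of groups and spaces, \emph{Rev. Mat. Iberoam.} 36 (2020), 1835--1886.

\bibitem[HMT22]{HMT22} D.~Hume, J.~M.~Mackay and R.~Tessera, Poincar\'e profiles of Lie groups and a coarse geometric dichotomy, \emph{Geom. Funct. Anal.} 32 (2022), 1063--1133.

\bibitem[Maz11]{Maz11} V.~Maz'ya, \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.

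\bibitem[NSW85]{NSW85} A.~Nagel, E.~M.~Stein and S.~Wainger, Balls and metrics defined by vector fields I: Basic properties, \emph{Acta Math.} 155 (1985), 103--147.

\bibitem[Pan89]{Pan89} P.~Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 14 (1989), 177--212.

\end{thebibliography}
\end{document}
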